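\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Zeros and shape of nonlocal eigenfunctions]{Zeros and shape of eigenfunctions of the fractional Laplacian and related operators}
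\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the operator $\psi(-\Delta)$ in a bounded domain with zero exterior condition, where $\psi$ is a Pick function. Examples include the fractional Laplacian, the logarithmic Laplacian and Riesz potentials. We prove Sturm's oscillation theorem for these operators: on an interval, the $n$th eigenfunction has exactly $n-1$ zeros. The same holds for the radial profiles of eigenfunctions in a ball, in every dimension and for every angular momentum. We also show that, for all $s\in(0,1)$, the ground state of $(-\Delta)^s$ is superharmonic in every bounded open set, concave on an interval and log-concave in a ball. The proof subtracts the eigenvalue from the symbol and divides out the resulting zero. This transformation of Pick functions turns the nonlocal equation into a Helmholtz equation whose source has constant sign.
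\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $\ph_n$ be the $n$th Dirichlet eigenfunction of a regular Sturm--Liouville operator on $(-1,1)$. Sturm's oscillation theorem says that $\ph_n$ has exactly $n-1$ zeros. Its usual proofs rely on the locality of the operator. Whether the theorem holds for the fractional Laplacian $(-\Delta)^s$, $s\in(0,1)$, is a question that goes back to Ba\~nuelos and Kulczycki \cite{bk}; see \cite{frank} for a survey of the area.

The following partial answers are known. For $s=1/2$, the number of zeros is at most $2n-2$ \cite{bk}. The eigenvalues are simple, which was proved for $s=1/2$ in \cite{kkms}, for $s\geq1/2$ in \cite{k12} and for all $s$ in \cite{fgmp}. The second radial eigenfunction changes sign exactly once, both in the whole space with a monotone potential \cite{fl,fls} and in a ball \cite{fw}. We are not aware of a result that gives the exact count for all $n$.

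A related problem concerns the ground state $\ph_1$. Ba\~nuelos, Kulczycki and M\'endez-Hern\'andez \cite{bkm} conjectured that it is concave on an interval and log-concave on a convex set. The first conjecture is the one-dimensional case of the question whether $\ph_1$ is superharmonic. Superharmonicity was proved for $s=1/2$ in \cite{bk} and for integer $1/s$ in \cite{ks,bd}. A computer-assisted proof for $s>1/2$ and balls of dimension at most $11$ was given in \cite{aj}.

In this paper we solve the oscillation problem and the superharmonicity problem for a class of operators that contains $(-\Delta)^s$. We call a function $\psi:(0,\infty)\to\R$ \emph{admissible} in dimension $d$ if
\begin{itemize}
\item $\psi$ extends to a Pick function holomorphic in $\C\setminus(-\infty,0]$;
\item $\psi$ is not a quotient of two polynomials of degree at most one;
\item $\psi(|\xi|^2)$ is locally integrable on $\R^d$.
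\end{itemize}
The functions $z^s$, $\sqrt{z+1}$ and $\log z$ are admissible, and so is $-z^{-\alpha/2}$ for $0<\alpha<\min\{d,2\}$. They correspond to the fractional, relativistic and logarithmic Laplacians, and to Riesz potentials. We write $L_\Omega$ for the operator $\psi(-\Delta)$ in a bounded open set $\Omega\subset\R^d$ with zero exterior condition (see Section~\ref{sec:op}). Each of its eigenvalues equals $\psi(\kappa^2)$ for a unique $\kappa>0$.

\begin{theorem}
\label{thm:interval}
Let $\psi$ be admissible in dimension one and let $\Omega=(-1,1)$. Denote by $\psi(\kappa_n^2)$ the $n$th eigenvalue of $L_\Omega$, and by $\ph_n$ a corresponding eigenfunction. Then
\[
\frac{(n-1)\pi}{2}<\kappa_n<\frac{n\pi}{2},
\]
and $\ph_n$ has exactly $n-1$ zeros in $(-1,1)$, all of them simple. Up to a change of sign,
\begin{equation}
\label{eq:interval}
\ph_n(x)=
\begin{cases}
\displaystyle A\cos(\kappa_nx)-\int_{(0,\infty)}\cosh(tx)\,\sigma(dt)&\text{if $n$ is odd},\\[10pt]
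\displaystyle A\sin(\kappa_nx)-\int_{(0,\infty)}\sinh(tx)\,\sigma(dt)&\text{if $n$ is even},
\end{cases}
\end{equation}
where the constant $A\neq0$ and the nonzero nonnegative measure $\sigma$ depend on $n$.
\end{theorem}

In the unit ball $B\subset\R^d$, the variables separate. There is a basis of eigenfunctions of the form $Y(x)f_{n,\ell}(|x|)$, where $Y$ is a homogeneous harmonic polynomial of degree $\ell\geq0$. For fixed $\ell$, we number the eigenvalues $\lambda_{n,\ell}=\psi(\kappa_{n,\ell}^2)$ in increasing order, starting from $n=1$. By $j_{\nu,n}$ we denote the $n$th positive zero of the Bessel function $J_\nu$.

\begin{theorem}
\label{thm:ball}
Let $\psi$ be admissible in dimension $d\geq2$, and put $\nu=\ell+d/2-1$. For all $n\geq1$ and $\ell\geq0$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item The profile $f_{n,\ell}$ has exactly $n-1$ zeros in $[0,1)$. They are positive and simple.
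\item We have $\kappa_{n,\ell}<j_{\nu,n}$. If $\nu>0$, then also $\kappa_{n,\ell}>j_{\nu-1,n}$.
\item We have $\lambda_{n,\ell}<\lambda_{n,\ell+1}<\lambda_{n+1,\ell}$.
\end{enumerate}
\end{theorem}

For $(-\Delta)^s$, the special case $\lambda_{1,1}<\lambda_{2,0}$ of (c) is a conjecture of Ba\~nuelos and Kulczycki, which was proved in \cite{fftw} after partial results in \cite{dkk}. Our last result describes the ground state.

\begin{theorem}
\label{thm:ground}
Let $\psi$ be admissible in dimension $d$. Let $\ph\geq0$ be an eigenfunction of $L_\Omega$ for the lowest eigenvalue $\psi(\kappa^2)$.
\begin{enumerate}[label=(\alph*)]
\item If $\psi(0^+)>-\infty$ and $\Omega$ is any bounded open set, then $-\Delta\ph\geq\kappa^2\ph$ in $\Omega$ in the sense of distributions. In particular, $\ph$ is superharmonic in $\Omega$.
\item If $\Omega$ is an interval, then $\ph$ is strictly concave in $\Omega$.
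\item If $\Omega$ is a ball, then $\ph$ is log-concave in $\Omega$.
\end{enumerate}
\end{theorem}

Our main tool resembles the transformation that Wszo{\l}a \cite[Proposition~5.1]{w} uses to construct random walks with prescribed first passage locations. He subtracts a constant from a generating function of Pick type, removes the zero that appears, and shows that the result stays in the same class. In \cite{w} the constant is an extremal value, and each application produces one nearest-neighbour level of the walk. We take the constant to be an eigenvalue. One application then produces the local operator $-\Delta-\kappa^2$, together with a nonlocal factor whose kernel has constant sign. We let this factor act on $(\psi(-\Delta)-\psi(\kappa^2))\ph$, which vanishes in $\Omega$. The result is a Helmholtz equation for $\ph$ in $\Omega$. The remaining difficulty is that its source has no obvious sign when $\ph$ oscillates. We overcome it in Lemma~\ref{lem:sign}.

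\begin{remark}
Several ingredients have earlier versions. The quotient in Proposition~\ref{prop:transformation} was used by Kwa\'snicki \cite{k11} to find the eigenfunctions on a half-line, where they are differences of a sine and a completely monotone function. For semi-infinite Toeplitz matrices, see \cite{kw}. Decompositions of eigenfunctions on an interval into an oscillating term and boundary layers appear in the asymptotic analysis of \cite{k12,ck}. Applying a second nonlocal operator to the eigenvalue equation is the idea of \cite{ks}. Lemma~\ref{lem:sign} resembles an argument for Toeplitz matrices with monotone symbols \cite{trench}. In Proposition~\ref{prop:location}, the upper bound is essentially that of \cite{cs}, and the lower bound refines the comparison with the Neumann Laplacian in \cite{nazarov}.
\end{remark}

\subsection{Organisation}
Section~\ref{sec:op} defines the operators and reduces the problem in a ball to radial functions. Sections~\ref{sec:bessel} and~\ref{sec:pick} collect the facts about Bessel functions and Pick functions that we need. The transformation and its consequences are the subject of Section~\ref{sec:tools}. The three theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:discussion} contains two examples and the questions that we leave open.

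\section{Operators}
\label{sec:op}

We use the unitary Fourier transform. Functions on $\Omega$ are real-valued and are extended by zero to $\R^d$. An admissible $\psi$ is strictly increasing and concave, see \eqref{eq:pick}. We write $\psi(\infty)\in(-\infty,\infty]$ for its limit at infinity. Put
\[
\E(u,v)=\int_{\R^d}\psi(|\xi|^2)\,\hat u(\xi)\,\overline{\hat v(\xi)}\,d\xi .
\]
For $u\in L^2(\Omega)$ we have $\|\hat u\|_\infty\leq C\|u\|_2$, so the negative part of $\psi$ contributes a bounded form on $L^2(\Omega)$. Hence $\E$ is bounded below and closable on $C_c^\infty(\Omega)$. Its closure is given by the same absolutely convergent integral, and its domain contains $H_0^1(\Omega)$. We define $L_\Omega$ to be the associated self-adjoint operator.

An eigenfunction $\ph$ with eigenvalue $\lambda$ satisfies
\begin{equation}
\label{eq:weak}
\int_{\R^d}\bigl(\psi(|\xi|^2)-\lambda\bigr)\hat\ph(\xi)\,\overline{\hat f(\xi)}\,d\xi=0
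\end{equation}
for $f\in C_c^\infty(\Omega)$, and also for $f=\ph$. The latter case shows that $\psi(0^+)<\lambda<\psi(\infty)$. Therefore $\lambda=\psi(\kappa^2)$ for a unique $\kappa>0$.

\begin{lemma}
\label{lem:spectrum}
The space $L^2(\Omega)$ has an orthonormal basis of eigenfunctions of $L_\Omega$. The eigenvalues have finite multiplicity and increase to $\psi(\infty)$.
\end{lemma}

\begin{proof}
For $c<\psi(\infty)$, the function $\max\{c-\psi(|\xi|^2),0\}$ is integrable. It is therefore the symbol of a Hilbert--Schmidt operator $K$ on $L^2(\Omega)$, and $L_\Omega\geq c-K$. Thus the spectrum below $\psi(\infty)$ is discrete. If $\psi(\infty)$ is finite, then $L_\Omega\leq\psi(\infty)$, and we have seen that $\psi(\infty)$ is not an eigenvalue.
\end{proof}

Let $\Omega=B$ be the unit ball, and let $Y$ be a homogeneous harmonic polynomial of degree $\ell$. When $d=1$, this means $Y(x)=1$ or $Y(x)=x$. Put $D=d+2\ell$. Bochner's relation \cite[Chapter~IV]{sw} states that the Fourier transform of $Y(x)f(|x|)$ is $(-i)^\ell Y(\xi)F(|\xi|)$, where $F(|\cdot|)$ is the Fourier transform of $f(|\cdot|)$ in $\R^D$. Consequently, the map $f(|\cdot|)\mapsto Yf(|\cdot|)$ preserves both the $L^2$ norm and the form $\E$, up to a common constant. It also preserves membership in the form core $H_0^1$ of the ball. Since $\E$ is invariant under orthogonal maps, we obtain the following reduction.

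\begin{lemma}
\label{lem:bochner}
The operator $L_B$ is the direct sum of its parts on the spaces of functions $Y(x)f(|x|)$, where $Y$ runs over an orthogonal basis of spherical harmonics. The part corresponding to $Y$ is unitarily equivalent to the radial part of $L_B$ in dimension $D=d+2\ell$, and the equivalence preserves the profile $f$.
\end{lemma}

Note that $\psi$ remains admissible in dimension $D\geq d$. We denote by $\psi(\kappa_n(D)^2)$ the $n$th radial eigenvalue in the unit ball of $\R^D$, counted with multiplicity. We use the same letter for a radial function and its profile.

\section{Bessel functions}
\label{sec:bessel}

Fix $D\geq1$. Let $\J(r)=\J_D(r)$ and $\I(r)=\I_D(r)$ be the averages of $\cos(r\omega_1)$ and $e^{r\omega_1}$ over the unit vectors $\omega\in\R^D$. The radial solutions of $\Delta u=-\kappa^2u$ in a ball are the multiples of $\J(\kappa|x|)$, and those of $\Delta u=t^2u$ are the multiples of $\I(t|x|)$. The function $\I$ is a power series in $r^2$ with positive coefficients, and $\I(tr_1)/\I(tr_0)\to\infty$ as $t\to\infty$ whenever $r_1>r_0\geq0$.

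The positive zeros of $\J$ are $z_n=z_n(D)=j_{D/2-1,n}$. We use the classical formulas \cite{watson}
\begin{equation}
\label{eq:bessel}
\J(r)=\prod_{k=1}^\infty\Bigl(1-\frac{r^2}{z_k^2}\Bigr),\quad
\J_D'(r)=-\frac rD\,\J_{D+2}(r),\quad
\bigl(r^{D}\J_{D+2}(r)\bigr)'=Dr^{D-1}\J_D(r).
\end{equation}
By the first of them, $-r\J'(r)/\J(r)=\sum_k2r^2/(z_k^2-r^2)$. This function increases from $0$ to $\infty$ on $[0,z_1)$, and from $-\infty$ to $\infty$ on each interval $(z_{n-1},z_n)$. On the $n$th of these intervals, let $c_{n-1}=c_{n-1}(D)$ be the point at which it equals $0$. Let $y_n=y_n(D)$ be the point at which it equals
\[
\theta=\max\{D-2,0\}.
\]
Thus $0=c_0<z_1<c_1<z_2<\ldots$, and $c_k$ are the critical points of $\J$.

\begin{lemma}
\label{lem:bessel}
For $n\geq1$ we have
\[
c_{n-1}(D)\leq y_n(D)<z_n(D),\qquad y_n(D+2)=z_n(D),\qquad c_n(D)=z_n(D+2).
\]
Moreover, $|\J(r)|\leq|\J(c_k)|$ for $r\geq c_k$.
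\end{lemma}

\begin{proof}
The inequalities hold by definition, and the two identities follow from \eqref{eq:bessel}. For the last assertion, the differential equation for $\J$ gives $(\J^2+\J'^2)'=-2(D-1)\J'^2/r\leq0$.
\end{proof}

\section{Pick functions}
\label{sec:pick}

A holomorphic function on the upper half-plane is a \emph{Pick function} if its imaginary part is nonnegative. The Pick functions that extend holomorphically across $(0,\infty)$, with real values there, are exactly the functions
\begin{equation}
\label{eq:pick}
\psi(z)=a+bz+\int_{[0,\infty)}\Bigl(\frac1{1+\tau}-\frac1{z+\tau}\Bigr)\rho(d\tau),
\end{equation}
where $a\in\R$, $b\geq0$, and $\rho$ is a nonnegative measure with $\int(1+\tau)^{-2}\rho(d\tau)<\infty$. The integrand in \eqref{eq:pick} has the sign of $z-1$ for every $\tau$.

Those functions \eqref{eq:pick} that are nonnegative on $(0,\infty)$ are called \emph{complete Bernstein functions}. They can be written as
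\begin{equation}
\label{eq:cbf}
\Psi(z)=\alpha+\beta z+\int_{(0,\infty)}\frac{z}{z+t^2}\,m(dt),
\end{equation}
where $\alpha,\beta\geq0$, and $m$ is a nonnegative measure with $\int(1+t^2)^{-1}m(dt)<\infty$. We refer to Chapter~6 of \cite{ssv} for both representations.

\section{Tools}
\label{sec:tools}

\subsection{Transformation of the symbol}
We first explain the form that the transformation of \cite{w} takes in the symmetric case. Let $G$ be the generating function of a symmetric sequence from the class studied there, and regard $\psi=1/G$ as a function of $z=2-x-x^{-1}$. Then Proposition~5.1 of \cite{w} says that $(\psi(z)-\psi(4))/(z-4)$ is a multiple of another such generating function. We need the same statement with an arbitrary positive number in place of $4$; see also \cite{k11}.

\begin{proposition}
\label{prop:transformation}
Let $\psi$ be a nonconstant function of the form \eqref{eq:pick}, and let $\kappa>0$. Then
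\begin{equation}
\label{eq:Psi}
\Psi(z)=\frac{z-\kappa^2}{\psi(z)-\psi(\kappa^2)}
\end{equation}
has the representation \eqref{eq:cbf}. If $\psi$ is admissible, then $m\neq0$.
\end{proposition}

\begin{proof}
By \eqref{eq:pick},
\[
\frac1{\Psi(z)}=b+\int_{[0,\infty)}\frac{\rho(d\tau)}{(\kappa^2+\tau)(z+\tau)}.
\]
The right-hand side is holomorphic and nonzero in $\C\setminus(-\infty,0]$. It is positive on $(0,\infty)$, and its imaginary part is nonpositive in the upper half-plane. Hence $\Psi$ is a complete Bernstein function. If $m=0$, then $\psi(z)=\psi(\kappa^2)+(z-\kappa^2)/(\alpha+\beta z)$, which is not admissible.
\end{proof}

From now on, $\psi$ is admissible and $\ph$ is an eigenfunction of $L_\Omega$ with eigenvalue $\lambda=\psi(\kappa^2)$. We denote by $m$ the measure given by Proposition~\ref{prop:transformation}. For $t>0$, define $w_t$ by
\begin{equation}
\label{eq:w}
\hat w_t(\xi)=\frac{\lambda-\psi(|\xi|^2)}{|\xi|^2+t^2}\,\hat\ph(\xi).
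\end{equation}
The function $\hat w_t$ is integrable on $\{|\xi|\leq1\}$ and square integrable on $\{|\xi|>1\}$. So $w_t$ is a real function in $L^\infty+L^2$, and Parseval's identity applies to its integral against any function in $L^2(\Omega)$.

\begin{proposition}
\label{prop:helmholtz}
We have $\Delta w_t=t^2w_t$ in $\Omega$. For every $f\in C_c^\infty(\Omega)$,
\begin{equation}
\label{eq:helmholtz}
\ip{\ph}{-\Delta f-\kappa^2f}=\int_{(0,\infty)}t^2\ip{w_t}{f}\,m(dt),
\end{equation}
and the integral converges absolutely.
\end{proposition}

\begin{proof}
The first assertion is a restatement of \eqref{eq:weak}. For the second, put
\[
g(\xi)=\bigl(\psi(|\xi|^2)-\lambda\bigr)\hat\ph(\xi)\,\overline{\hat f(\xi)}.
\]
By \eqref{eq:Psi}, the function $\Psi(|\xi|^2)g(\xi)$ equals $(|\xi|^2-\kappa^2)\hat\ph(\xi)\overline{\hat f(\xi)}$. It is therefore integrable, and its integral is the left-hand side of \eqref{eq:helmholtz}.

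All terms in \eqref{eq:cbf} are nonnegative, so we may substitute \eqref{eq:cbf} and apply Fubini's theorem. By \eqref{eq:weak} for $f$ and for $\Delta f$, the integrals of $g$ and $|\xi|^2g$ vanish. This removes the terms with $\alpha$ and $\beta$. It also gives
\[
\int_{\R^d}\frac{|\xi|^2}{|\xi|^2+t^2}\,g(\xi)\,d\xi=-t^2\int_{\R^d}\frac{g(\xi)}{|\xi|^2+t^2}\,d\xi=t^2\ip{w_t}{f},
\]
which proves \eqref{eq:helmholtz}.
\end{proof}

The next lemma holds for every eigenfunction, however much it oscillates.

\begin{lemma}
\label{lem:sign}
For every $t>0$, we have $\ip{w_t}{\ph}>0$.
\end{lemma}

\begin{proof}
Divide \eqref{eq:weak} with $f=\ph$ by $\kappa^2+t^2$, and add the result to Parseval's identity for $\ip{w_t}{\ph}$. This gives
\[
\ip{w_t}{\ph}=\int_{\R^d}\frac{\bigl(\psi(|\xi|^2)-\psi(\kappa^2)\bigr)\bigl(|\xi|^2-\kappa^2\bigr)}{(|\xi|^2+t^2)(\kappa^2+t^2)}\,|\hat\ph(\xi)|^2\,d\xi .
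\]
Since $\psi$ is strictly increasing, the fraction is positive for $|\xi|\neq\kappa$.
\end{proof}

\subsection{Radial eigenfunctions}
In the rest of this section, $\Omega=B$ is the unit ball of $\R^D$.

\begin{proposition}
\label{prop:radial}
Let $\ph$ be a radial eigenfunction with eigenvalue $\psi(\kappa^2)$. After replacing $\ph$ by $-\ph$ if necessary, we have, for $0\leq r<1$,
\begin{equation}
\label{eq:radial}
\ph(r)=A\J(\kappa r)-h(r),\qquad h(r)=\int_{(0,\infty)}\I(tr)\,\sigma(dt),
\end{equation}
where $A\in\R$ and $\sigma$ is a nonzero nonnegative measure. The function $h$ is real-analytic in $B$, it satisfies $\Delta h+\kappa^2h>0$, and
\begin{equation}
\label{eq:boundary}
0<h(r)<A\J(\kappa)\qquad\text{for }0\leq r<1.
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1.} We determine the sign of $w_t$. This function is radial and solves $\Delta w_t=t^2w_t$ in $B$. Hence $w_t(x)=\gamma(t)\I(t|x|)$ in $B$ for some $\gamma(t)\in\R$. Lemma~\ref{lem:sign} now reads
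\[
\gamma(t)\Phi(t)>0,\qquad\text{where}\quad\Phi(t)=\int_B\ph(x)\I(t|x|)\,dx .
\]
Thus the continuous function $\Phi$ has no zeros in $(0,\infty)$. We choose the sign of $\ph$ so that $\Phi>0$. Then $\gamma(t)=\ip{w_t}{\ph}/\Phi(t)$ is positive and continuous on $(0,\infty)$.

\textit{Step 2.} We prove \eqref{eq:radial}. Define the nonzero measure
\[
\sigma(dt)=\frac{t^2\gamma(t)}{t^2+\kappa^2}\,m(dt).
\]
Fix $r<1$, and apply Proposition~\ref{prop:helmholtz} to a nonzero $f\geq0$ supported in $\{r<|x|<1\}$. Since $\I$ is increasing, we find that
\[
p(r)=\int_{(0,\infty)}(t^2+\kappa^2)\,\I(tr)\,\sigma(dt)<\infty .
\]
Therefore $h$ and $p$ are power series in $r^2$ with positive coefficients, convergent for $r<1$. In particular, $h$ is positive and strictly increasing.

By Fubini's theorem, $\Delta h+\kappa^2h=p>0$. On the other hand, \eqref{eq:helmholtz} says that $\Delta\ph+\kappa^2\ph=-p$ in $B$. So $\ph+h$ is a radial solution of the Helmholtz equation, and it equals $A\J(\kappa r)$ for some $A$.

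\textit{Step 3.} We prove \eqref{eq:boundary}. Since $h$ is increasing, the limit $\ph(1^-)=A\J(\kappa)-h(1^-)$ exists in $[-\infty,\infty)$. Suppose that it is negative. Then $\ph\leq-\varepsilon$ on some interval $(r_0,1)$, where $\varepsilon>0$. For $r_1\in(r_0,1)$ we get
\[
\Phi(t)\leq\|\ph\|_1\,\I(tr_0)-\varepsilon\,\bigl|\{r_1<|x|<1\}\bigr|\,\I(tr_1).
\]
The right-hand side is negative for large $t$, which contradicts Step~1. Hence $h(1^-)\leq A\J(\kappa)$, and \eqref{eq:boundary} follows because $h$ is strictly increasing.
\end{proof}

\subsection{Location of the eigenvalues}

\begin{proposition}
\label{prop:location}
For every $n\geq1$, we have $y_n(D)<\kappa_n(D)<z_n(D)$.
\end{proposition}

\begin{proof}
We write $\kappa=\kappa_n(D)$.

\textit{Step 1.} We prove the upper bound. Let $u$ be a unit vector in the span of the first $n$ radial Dirichlet eigenfunctions of $-\Delta$ in $B$. By Jensen's inequality,
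\[
\E(u,u)\leq\psi\bigl(\|\nabla u\|_2^2\bigr)\leq\psi(z_n^2).
\]
The min-max principle gives $\kappa\leq z_n$. Equality is impossible, since $\J(\kappa)\neq0$ by \eqref{eq:boundary}.

\textit{Step 2.} We compare the Laplacian on $\R^D$ with a Robin Laplacian. Let $R$ be the operator on radial functions in $L^2(B)$ associated with the form
\[
Q(v)=\int_B|\nabla v|^2+\theta\int_{\partial B}v^2 .
\]
Its eigenvalues are $y_k^2$, with eigenfunctions $\J(y_k|x|)$. For radial $v\in H^1(\R^D)$ we have
\begin{equation}
\label{eq:robin}
Q(v)\leq\int_{\R^D}|\nabla v|^2 .
\end{equation}
This is clear if $D\leq2$. If $D\geq3$, it follows from the Cauchy--Schwarz inequality
\[
v(1)^2\leq\frac1{D-2}\int_1^\infty v'(r)^2r^{D-1}\,dr .
\]
Let $u\in L^2(B)$ be radial and let $\tau>0$. Taking the supremum over radial $v\in H^1(\R^D)$ and using \eqref{eq:robin}, we obtain
\begin{equation}
\label{eq:resolvent}\int_{\R^D}\frac{|\hat u(\xi)|^2}{|\xi|^2+\tau}\,d\xi
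=\sup_v\Bigl(2\ip uv-\int_{\R^D}\bigl(|\nabla v|^2+\tau v^2\bigr)\Bigr)
\leq\ip{u}{(R+\tau)^{-1}u}.
\end{equation}

\textit{Step 3.} We prove the lower bound. Since $\kappa>0$, we may assume that $y_n>0$. Choose a unit vector $u$ in the span of the first $n$ radial eigenfunctions of $L_B$ that is orthogonal to the first $n-1$ eigenfunctions of $R$. Then \eqref{eq:resolvent} yields
\begin{equation}
\label{eq:compare}
\int_{\R^D}\frac{|\hat u(\xi)|^2}{|\xi|^2+\tau}\,d\xi\leq\frac1{y_n^2+\tau}
\end{equation}
for $\tau>0$. By monotone convergence, this also holds for $\tau=0$. If $b>0$ in \eqref{eq:pick}, then $u\in H^1(\R^D)$, and \eqref{eq:robin} gives $\|\nabla u\|_2^2\geq y_n^2$. Equality in any one of these inequalities forces $u$ to be a multiple of $\J(y_n|x|)$ in $B$.

We now insert \eqref{eq:pick} into $\E(u,u)$. Tonelli's theorem applies separately on $\{|\xi|<1\}$ and $\{|\xi|>1\}$, and we arrive at
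\[
\psi(\kappa^2)\geq\E(u,u)\geq\psi(y_n^2).
\]
Suppose that $\kappa=y_n$. Equality on the left means that $u$ is an eigenfunction of $L_B$ with eigenvalue $\psi(\kappa^2)$. Since $b>0$ or $\rho\neq0$, equality on the right means that $u$ is a multiple of $\J(\kappa|x|)$. Then $\Delta u+\kappa^2u=0$ in $B$, which contradicts Proposition~\ref{prop:radial}. Hence $\kappa>y_n$.
\end{proof}

Since $z_n<y_{n+1}$, Proposition~\ref{prop:location} shows in particular that the radial eigenvalues are simple.

\section{Proofs of the main results}
\label{sec:proofs}

\subsection{Proofs of Theorems~\ref{thm:interval} and~\ref{thm:ball}}
Both theorems follow from one statement about radial functions.

\begin{proposition}
\label{prop:zeros}
For every $D\geq1$, the profile of the $n$th radial eigenfunction in the unit ball of $\R^D$ has exactly $n-1$ zeros in $[0,1)$. They are positive and simple.
\end{proposition}

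\begin{proof}
Write $\kappa=\kappa_n(D)$ and $u(r)=A\J(\kappa r)$, so that $\ph=u-h$ by Proposition~\ref{prop:radial}. We show that each zero of $u$ gives rise to exactly one zero of $\ph$.

\textit{Step 1.} By Lemma~\ref{lem:bessel} and Proposition~\ref{prop:location}, we have $c_{n-1}<\kappa<z_n$. Hence the zeros of $u$ in $[0,1]$ are the $n-1$ points $z_k/\kappa$, where $1\leq k\leq n-1$. They divide $[0,1)$ into intervals $U_0,\ldots,U_{n-1}$, on which $u$ has alternating signs. The interval $U_k$ contains the point $r_k=c_k/\kappa$. In particular, $r_0=0\in U_0$.

We call $U_k$ \emph{positive} if $u>0$ on $U_k$. Each zero of $u$ is an endpoint of exactly one positive interval. Outside the positive intervals we have $\ph\leq-h<0$.

\textit{Step 2.} Fix a positive interval $U_k$ and put $q=h/u$ on it, so that $\ph=u\,(1-q)$. The function
\[
W=r^{D-1}u^2q'=r^{D-1}(uh'-u'h)
\]
satisfies $W'=r^{D-1}u\,(\Delta h+\kappa^2h)>0$ for $r>0$. If $k=0$, then also $W(0)=0$. It follows that $q'$ vanishes at no more than one point of $U_k$. If such a point exists, then $q$ is strictly decreasing to its left and strictly increasing to its right. Otherwise $q$ is strictly monotone.

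By Lemma~\ref{lem:bessel} and \eqref{eq:boundary},
\[
u(r_k)=|A|\,|\J(c_k)|\geq|A|\,|\J(\kappa)|>h(r_k).
\]
Thus $q(r_k)<1$, and so $\ph(r_k)>0$. Moreover, $q'\neq0$ wherever $q=1$.

\textit{Step 3.} Let $e\neq r_k$ be an endpoint of $U_k$. If $u(e)=0$, then $q$ tends to $\infty$ at $e$. By Step~2, $q$ takes the value $1$ exactly once between $r_k$ and $e$. At that point $\ph'=-uq'\neq0$.

The only other possibility is $e=1$. Then $q(1^-)\leq1$ by \eqref{eq:boundary}. Together with $q(r_k)<1$ and Step~2, this gives $q<1$ on $[r_k,1)$.

Therefore $\ph$ has as many zeros as $u$, and all of them are simple. Finally, $\ph(0)>0$ if $U_0$ is positive, and $\ph(0)<0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
By Lemma~\ref{lem:bochner}, the even eigenfunctions are the radial ones for $D=1$. The odd ones have the form $xf(|x|)$, where $f$ is a radial eigenfunction for $D=3$. Since $\J_1(r)=\cos r$ and $\J_3(r)=r^{-1}\sin r$, Proposition~\ref{prop:location} gives
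\[
(k-1)\pi<\kappa_k(1)<(k-\tfrac12)\pi<\kappa_k(3)<k\pi .
\]
Hence $\kappa_{2k-1}=\kappa_k(1)$ and $\kappa_{2k}=\kappa_k(3)$, which proves the bounds for $\kappa_n$.

By Proposition~\ref{prop:zeros}, $\ph_{2k-1}$ has $2(k-1)$ zeros and $\ph_{2k}$ has $2(k-1)+1$ zeros, all of them simple. Formula \eqref{eq:interval} is \eqref{eq:radial} with $\I_1(r)=\cosh r$ and $\I_3(r)=r^{-1}\sinh r$. In the second case, we absorb the factors $1/\kappa_n$ and $1/t$ into $A$ and $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Put $D=d+2\ell$, so that $\kappa_{n,\ell}=\kappa_n(D)$ by Lemma~\ref{lem:bochner}. Part (a) is Proposition~\ref{prop:zeros}. Part (b) is Proposition~\ref{prop:location}, because $z_n(D)=j_{\nu,n}$, and $y_n(D)=z_n(D-2)=j_{\nu-1,n}$ for $D\geq3$. For (c), we combine Proposition~\ref{prop:location} with Lemma~\ref{lem:bessel}:
\[
\kappa_n(D)<z_n(D)=y_n(D+2)<\kappa_n(D+2)<z_n(D+2)=c_n(D)<\kappa_{n+1}(D).\qedhere
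\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ground}}

\begin{proof}[Proof of Theorem~\ref{thm:ground}]
\textit{Step 1.} We prove (a). Adding a constant to $\psi$ changes neither $\ph$ nor $\kappa$, so we may assume that $\psi(0^+)=0$. Then $\psi$ is a complete Bernstein function, and $e^{-\varepsilon\psi(-\Delta)}$ is the transition semigroup of a subordinate Brownian motion. The semigroup $e^{-\varepsilon L_\Omega}$ belongs to the same process killed on leaving $\Omega$; see Section~4.4 of \cite{fot}. Since $\ph\geq0$, it follows that
\[
e^{-\varepsilon\psi(-\Delta)}\ph\geq e^{-\varepsilon\lambda}\ph\qquad\text{almost everywhere on }\R^d,
\]
where $\lambda=\psi(\kappa^2)$.

Let $f\in C_c^\infty(\Omega)$ be nonnegative. Then $v=(t^2-\Delta)^{-1}f$ is a nonnegative Schwartz function. We integrate the last inequality against $v$ and divide by $\varepsilon$:
\[
\int_{\R^d}\frac{e^{-\varepsilon\psi(|\xi|^2)}-e^{-\varepsilon\lambda}}{\varepsilon}\,\hat\ph(\xi)\,\overline{\hat v(\xi)}\,d\xi\geq0 .
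\]
As $\varepsilon\to0^+$, the left-hand side tends to $\ip{w_t}{f}$, by dominated convergence and \eqref{eq:w}. Thus $\ip{w_t}{f}\geq0$ for all $t>0$. Now \eqref{eq:helmholtz} gives $\ip{\ph}{-\Delta f-\kappa^2f}\geq0$, as claimed.

\textit{Step 2.} We prove (b) and (c). Admissibility is preserved by the substitution $z\mapsto cz$ with $c>0$, so we may assume that $\Omega=B$. By Theorem~\ref{thm:interval} and Theorem~\ref{thm:ball}(c), the ground state is the first radial eigenfunction. Since $\ph\geq0$, we have $\Phi>0$, so \eqref{eq:radial} holds with no change of sign. As $\kappa<z_1$, the function $\J(\kappa|x|)$ is positive on $\overline B$. By \eqref{eq:boundary}, $A>0$.

If $d=1$, then $\ph''(x)=-A\kappa^2\cos(\kappa x)-h''(x)<0$, which proves (b).

For general $d$, we write
\[
\ph(x)=\J(\kappa|x|)\Bigl(A-\int_{(0,\infty)}\frac{\I(t|x|)}{\J(\kappa|x|)}\,\sigma(dt)\Bigr).
\]
The first factor is log-concave in $B$ by the product formula in \eqref{eq:bessel}. The function $\I(t|x|)$ is an average of the exponentials $e^{t\omega\cdot x}$, so it is log-convex. The integrand is therefore log-convex, and hence convex. So the second factor is concave. It is also positive, by Proposition~\ref{prop:zeros} with $n=1$. Thus $\ph$ is a product of two log-concave functions, which proves (c).
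\end{proof}

\section{Discussion and examples}
\label{sec:discussion}

The functions that we excluded from the admissible class show where the bounds in Theorem~\ref{thm:ball}(b) come from.

\begin{example}
For $\psi(z)=z$, the operator $L_B$ is the Dirichlet Laplacian, and $\kappa_n(D)=z_n(D)$. For $\psi(z)=-1/z$ and $D\geq3$, the operator $-L_B$ is the Newtonian potential. Outside $B$, the potential of a radial function is a multiple of $|x|^{2-D}$. This imposes the Robin condition with coefficient $D-2$, and so $\kappa_n(D)=y_n(D)$. In both cases $m=0$ and $h=0$. For admissible $\psi$, the function $h$ measures the deviation of the eigenfunction from a solution of the Helmholtz equation.
\end{example}

The argument also applies to the symmetric sequences from the class studied in \cite{w}.

\begin{example}
Let $a(k)=\int_{[0,1)}s^{|k|}\mu(ds)$ be a summable sequence on $\Z$, where $\mu$ is a nonnegative measure with $\mu((0,1))>0$. We claim that the Perron eigenvector $u$ of the matrix $(a(i-j))_{1\leq i,j\leq N}$ is concave.

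With $z=2-x-x^{-1}$, the generating function of $a$ equals
\[
\int_{[0,1)}\frac{1-s^2}{(1-s)^2+sz}\,\mu(ds)=-\psi(z),
\]
where $\psi$ has the form \eqref{eq:pick}. Hence convolution with $a$ is the operator $-\psi(-\Delta)$, where $\Delta$ is now the discrete Laplacian. The Perron eigenvalue is $-\psi(\kappa^2)$ for some $\kappa\in(0,2)$.

Extend $u$ by zero and put $g=a*u+\psi(\kappa^2)u$. This sequence is nonnegative and vanishes on $\{1,\ldots,N\}$. By Proposition~\ref{prop:transformation}, $-\Delta u-\kappa^2u=-\Psi(-\Delta)g$. For $1\leq k\leq N$, the right-hand side equals
\[
\beta\bigl(g(k-1)+g(k+1)\bigr)+\int_{(0,\infty)}t^2\bigl((t^2-\Delta)^{-1}g\bigr)(k)\,m(dt)\geq0 .
\]
Thus $u(k-1)+u(k+1)\leq(2-\kappa^2)u(k)$, as claimed.
\end{example}

We do not prove the log-concavity conjecture of \cite{bkm} for general convex sets. Proposition~\ref{prop:helmholtz} and Lemma~\ref{lem:sign} hold in every bounded open set, but only for radial functions in a ball do the solutions of $\Delta w=t^2w$ form a one-dimensional space. This is what allowed us to pass from the sign of $\ip{w_t}{\ph}$ to an explicit description of $w_t$. We also leave open whether the zeros of consecutive eigenfunctions interlace, and whether the exact count survives the addition of a radially nondecreasing potential. For the second radial eigenfunction of the fractional Laplacian it does, by \cite{fls,fw}.

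\end{document}
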